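\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathcal{R}}
\newcommand{\Rdb}{{\mathbb R}}
\newcommand{\Zdb}{{\mathbb Z}}
\newcommand{\Ndb}{{\mathbb N}}
\newcommand{\Edb}{{\mathbb E}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Out}{\operatorname{Out}}

\begin{document}

\title[Property (T) and locally indicable groups]{Convex hulls of measurable cocycles with applications to property (T) and locally indicable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every measurable cocycle over an ergodic probability measure preserving action of a Kazhdan group, with values in a countable locally indicable group, is a coboundary. The same holds for cocycles of ergodic equivalence relations with property (T). No integrability, finite generation or approximation property is assumed, so the theorem applies to all residually torsion-free nilpotent groups, and in particular to Torelli groups. The main tool is an order theoretic counterpart of Zimmer's algebraic hull: a cocycle over a strongly ergodic action always has a smallest reduction to a relatively convex subgroup. As an application, a cocycle from a Kazhdan group to a mapping class group or to $\Out(F_n)$ reduces to a finite subgroup exactly when the induced cocycle on homology does.
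\end{abstract}

\maketitle

\section{Introduction}

Recall that a group $G$ is {\em locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Zdb$. The class is large. It contains the bi-orderable groups, the residually torsion-free nilpotent groups, the torsion-free one-relator groups \cite{Bro}, and, by Thurston's stability theorem \cite{Thu}, every group of orientation preserving $C^1$ diffeomorphisms of $[0,1]$ (see \cite{DNR} for the general theory). A homomorphism from a discrete group with Kazhdan's property (T) to such a group is trivial, because its image is finitely generated and has finite abelianization.

In measured group theory the role of homomorphisms is taken by cocycles $c : \Gamma \times X \to G$ over an ergodic probability measure preserving (p.m.p.) action of $\Gamma$ on $X$. The question treated here is whether the observation above survives in this setting: {\em if $\Gamma$ has property} (T) {\em and $G$ is countable and locally indicable, must $c$ be a coboundary?} We have not seen this recorded as a formal conjecture. It is however a case which the existing rigidity theorems leave open, as we now explain.

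Cocycles of Kazhdan groups with values in an amenable group reduce to a compact subgroup, by work of Schmidt and Zimmer (see \cite{Sch} and \cite[Theorem 9.1.1]{Zim}). Jolissaint extended this to targets with the Haagerup property \cite{Jol}, and Adams and Spatzier treated targets acting on trees \cite{AS}. Together these results handle groups, such as poly-free groups, which can be dismantled in finitely many steps. For cocycles into the $C^1$ diffeomorphisms of the interval, Witte and Zimmer obtained a form of Thurston stability \cite{WZ}, but the trivialization there takes place among homeomorphisms, and not in a given countable subgroup. Guirardel, Horbez and L\'ecureux \cite{GHL} proved that cocycles with values in $\Out(F_n)$ or in a mapping class group reduce to finite subgroups, when the source is a higher rank group or lattice. Their proof uses the Weyl group of the source. As far as we know the question above was open for general Kazhdan sources already when $G$ is a Torelli group.

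The difficulty is easy to locate. Let $G$ be residually torsion-free nilpotent. The theorem on amenable targets reduces $c$ to each term of a decreasing sequence of normal subgroups with trivial intersection. For a homomorphism this ends the argument, and this is how Torelli groups are handled by Bridson and Wade \cite{BW}. For a cocycle each reduction needs a new change of coordinates, and these need not converge. In general they do not: a residually finite Kazhdan group acting on its profinite completion gives a counterexample (such actions are the subject of \cite{Io}).

We show that the changes of coordinates do converge when the coset spaces carry invariant linear orders and the action is strongly ergodic. This gives an affirmative answer to the question, for all locally compact second countable Kazhdan groups and for all ergodic p.m.p.\ equivalence relations with property (T) (Theorem \ref{main}). It is natural to ask further whether the von Neumann algebra of a locally indicable group can contain a II$_1$ subfactor with property (T). We do not settle that question.

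The paper is arranged as follows. Section \ref{prel} collects the facts about orders and cocycles that we need. Section \ref{cond} contains the main estimate. There we use conditional expectations to build almost invariant sets in a lexicographic product of ordered $G$-sets. In Section \ref{hull} we deduce the existence of the convex hull of a cocycle. Property (T) first appears in Section \ref{kaz}, where we also dispose of the residual case described above. The general theorem is proved in Section \ref{gen}, and Section \ref{app} gives applications to Torelli groups and to orbit equivalence.

Throughout, $G$ is a countable group with identity $e$, and $(p_g)_{g \in G}$ is a fixed family of strictly positive numbers with sum $1$. The letter $\Gamma$ denotes a locally compact second countable group, acting ergodically on a standard probability space $(X,\mu)$ and preserving the measure class. Maps and sets are Borel. As in \cite{GHL}, identities involving elements of $\Gamma$, including the action law, are required to hold almost everywhere for each fixed choice of those elements.

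\section{Preliminaries on orders and cocycles} \label{prel}

An {\em ordered $G$-set} is a nonempty countable set with an action of $G$ and a $G$-invariant linear order. A subgroup $H$ of $G$ is {\em relatively convex} if $G/H$ can be made into an ordered $G$-set (see \cite{ADS}). Thus the relatively convex subgroups are the point stabilizers in ordered $G$-sets.

\begin{lemma} \label{trans}
If $K$ is relatively convex in $H$, and $H$ is relatively convex in $G$, then $K$ is relatively convex in $G$.
\end{lemma}

\begin{proof}
Compare two points of $G/K$ by their images in $G/H$ when these differ. Otherwise write the points as $ghK$ and $gh'K$ with $h,h' \in H$, and compare $hK$ with $h'K$. The outcome does not depend on the choice of $g$, since the order on $H/K$ is $H$-invariant. This defines a $G$-invariant linear order.
\end{proof}

We call an ordered $G$-set $\Omega$ {\em amenable} if there are unit vectors $v_n \in \ell^2(\Omega)$ with $\| g v_n - v_n \| \to 0$ for each $g \in G$.

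We will use local indicability only through the following classical theorem of Brodski\u{\i} \cite{Bro} and Conrad \cite{Con} (see also \cite{DNR}). A locally indicable group has a left-invariant linear order, called Conradian, with this property: if $K \subsetneq L$ are convex subgroups with no convex subgroup strictly between them, then $K$ is normal in $L$ and $L/K$ embeds in $(\Rdb,+)$. For any left-invariant order the convex subgroups form a chain. Each of them is relatively convex, since its left cosets are convex sets.

\begin{lemma} \label{li}
A nontrivial countable locally indicable group $H$ has an amenable ordered $H$-set with no fixed point.
\end{lemma}

\begin{proof}
Fix a Conradian order, and let $K$ be the union of all proper convex subgroups. This is a convex subgroup.

If $K \neq H$ then $K$ is the largest proper convex subgroup, so that $H/K$ is a nontrivial countable subgroup of $\Rdb$. Take $\Omega = H/K$, and take for $v_n$ the normalized indicator functions of a F{\o}lner sequence.

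If $K = H$ then, since $H$ is countable, it is the union of an increasing sequence $(K_n)$ of proper convex subgroups. Let $\Omega$ be the disjoint union of the sets $H/K_n$, ordered first by the index $n$. There is no fixed point. Let $v_n$ be the point mass at the coset $K_n$. Each $h \in H$ fixes $v_n$ for all large $n$.
\end{proof}

A {\em cocycle} is a map $c : \Gamma \times X \to G$ with $c(\gamma\delta,x) = c(\gamma,\delta x)\, c(\delta,x)$. For $f : X \to G$ we put
$$c^f(\gamma,x) = f(\gamma x)^{-1} c(\gamma,x) f(x),$$
and say that $c^f$ is {\em cohomologous} to $c$. We call $c$ a {\em coboundary} if $c^f = e$ for some $f$. A map $F$ from $X$ to a $G$-space is {\em equivariant} (for $c$) if $F(\gamma x) = c(\gamma,x) F(x)$. Note that $F$ is equivariant for $c$ if and only if $x \mapsto f(x)^{-1}F(x)$ is equivariant for $c^f$.

We say that $c$ {\em reduces} to a subgroup $H$ if there is an equivariant map $F : X \to G/H$. In that case we may choose $f : X \to G$ with $F(x) = f(x)H$, and then $c^f$ takes its values in $H$. In particular $c$ is a coboundary exactly when it reduces to $\{ e \}$. By ergodicity, an equivariant map into a countable $G$-set takes its values almost everywhere in one orbit.

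Finally, we call the action of $\Gamma$ {\em strongly ergodic} if $\mu(A_n)(1-\mu(A_n)) \to 0$ whenever the sets $A_n \subset X$ satisfy $\mu(A_n \, \triangle \, \gamma^{-1} A_n) \to 0$ for each $\gamma \in \Gamma$.

\section{Conditional expectations and almost invariant sets} \label{cond}

In this section $\Omega_1, \Omega_2, \ldots$ are ordered $G$-sets. We give $\Omega = \prod_i \Omega_i$ the product topology, the diagonal action of $G$, and the lexicographic order. The action preserves this order. Write $B_n(\omega)$ for the set of points whose first $n$ coordinates agree with those of $\omega$. These sets form a countable partition of $\Omega$, and $g B_n(\omega) = B_n(g\omega)$.

\begin{lemma} \label{emb}
There is a continuous strictly increasing map $\Omega \to \Rdb$.
\end{lemma}

\begin{proof}
The elements of any countable linear order may be represented, in the correct order, by pairwise disjoint nondegenerate closed subintervals of the interior of a given interval, all as short as we please. Indeed one places them one at a time, always leaving gaps. Apply this to $\Omega_1$ inside $[0,1]$, then to $\Omega_2$ inside each of the resulting intervals, and so on, using lengths at most $2^{-n}$ at stage $n$. Send $\omega$ to the unique point of the nested sequence of intervals determined by its coordinates.
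\end{proof}

The measure in the next result is not assumed to be quasi-invariant. The idea is that at a fine enough scale each element of $G$ multiplies measure by a nearly constant factor. Since it also preserves the order, it must nearly preserve the position of a point relative to the median of its cell.

\begin{proposition} \label{ai}
Let $\nu$ be a Borel probability measure on $\Omega$ without atoms. Then there are Borel sets $E_n \subset \Omega$ such that $\nu(E_n) \to \frac{1}{2}$ and
$$\nu(E_n \, \triangle \, g^{-1} E_n) \to 0, \qquad g \in G .$$
\end{proposition}

\begin{proof}
Put $\lambda = \sum_g p_g \, g_* \nu$. This is a quasi-invariant probability measure without atoms, and $\nu \ll \lambda$. Let $\Edb_n$ be the $\lambda$-preserving conditional expectation onto the functions of the first $n$ coordinates. By the martingale convergence theorem, $\Edb_n u \to u$ almost everywhere and in $L^1(\lambda)$ for each $u \in L^1(\lambda)$. Define
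$$q_n(\omega) = \frac{\lambda(\{ \eta \in B_n(\omega) : \eta < \omega \})}{\lambda(B_n(\omega))}$$
when the denominator is positive, which it is for $\lambda$-almost every $\omega$, and $q_n(\omega) = 0$ otherwise.

We first find the limiting distribution of $q_n$. Let $B$ be a cell of level $n$ with $\lambda(B) > 0$. By Lemma \ref{emb} we may view $\lambda(B)^{-1}\lambda_{|B}$ as an atomless probability measure on $\Rdb$, and then $q_n$ agrees on $B$ with its distribution function. So $q_n$ is Borel, and is uniformly distributed in $[0,1]$ on each such cell. Let $h = d\nu/d\lambda$. Since $\Edb_n h$ is constant on cells, $q_n$ is uniformly distributed with respect to $(\Edb_n h) \, \lambda$. Hence for any interval $J \subset [0,1]$ we have
\begin{equation} \label{unif}
\big| \, \nu(\{ q_n \in J \}) - |J| \, \big| \leq \| h - \Edb_n h \|_{L^1(\lambda)} \to 0 .
\end{equation}

Next fix $g \in G$. Let $D$ be the density of the measure $A \mapsto \lambda(gA)$ with respect to $\lambda$, so that $D \in L^1(\lambda)$ and $D > 0$ almost everywhere. Write $D_n = \Edb_n D$. Suppose that $B = B_n(\omega)$ has positive measure, and let $I = \{ \eta \in B : \eta < \omega \}$. Then $gB = B_n(g\omega)$ and $gI = \{ \eta \in gB : \eta < g\omega \}$. Therefore
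$$q_n(g\omega) = \frac{\lambda(gI)}{\lambda(gB)} = \frac{\int_I D \, d\lambda}{D_n(\omega) \, \lambda(B)} , \qquad
q_n(\omega) = \frac{\int_I D_n \, d\lambda}{D_n(\omega) \, \lambda(B)} .$$
Subtracting, we obtain
$$| q_n(g\omega) - q_n(\omega) | \leq \frac{\Edb_n(|D - D_n|)(\omega)}{D_n(\omega)} .$$
The numerator has $L^1$-norm $\| D - D_n \|_1$, which tends to $0$. The denominator converges almost everywhere to $D > 0$. Thus $q_n \circ g - q_n \to 0$ in $\lambda$-measure, and hence also in $\nu$-measure.

Set $E_n = \{ q_n \leq \frac{1}{2} \}$. By (\ref{unif}) we have $\nu(E_n) \to \frac{1}{2}$. For $0 < \epsilon < \frac{1}{2}$,
$$E_n \, \triangle \, g^{-1} E_n \subset \{ | q_n \circ g - q_n | > \epsilon \} \cup \{ | q_n - \tfrac{1}{2} | \leq \epsilon \} .$$
The $\nu$-measure of the first set on the right tends to $0$, and that of the second tends to $2\epsilon$ by (\ref{unif}). Since $\epsilon$ is arbitrary we are done.
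\end{proof}

\begin{theorem} \label{prod}
Suppose that the action of $\Gamma$ is strongly ergodic. Let $c : \Gamma \times X \to G$ be a cocycle, and let $F_i : X \to \Omega_i$ be equivariant maps, for $i \in \Ndb$. Then $F = (F_i) : X \to \Omega$ takes its values almost everywhere in a single $G$-orbit.
\end{theorem}

\begin{proof}
The map $F$ is equivariant. Let $\nu = F_* \mu$, and suppose that $\nu$ has no atoms. Take $E_n$ as in Proposition \ref{ai} and put $A_n = F^{-1}(E_n)$, so that $\mu(A_n) \to \frac{1}{2}$. If $\gamma \in \Gamma$ and $S \subset G$ is finite, equivariance gives
$$\mu(A_n \, \triangle \, \gamma^{-1} A_n) \leq \mu(\{ x : c(\gamma,x) \notin S \}) + \sum_{g \in S} \nu(E_n \, \triangle \, g^{-1} E_n) .$$
Letting first $n \to \infty$ and then $S \nearrow G$ shows that the left side tends to $0$. This contradicts strong ergodicity.

Thus $\nu$ has an atom $\omega$. The set $F^{-1}(G\omega)$ is invariant and has positive measure, so it is conull.
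\end{proof}

\begin{example} \label{exs}
1)\ The orders cannot be dispensed with. Let $\Gamma = G = SL_3(\Zdb)$ act by translation on its profinite completion $X$, and let $c(\gamma,x) = \gamma$. The action is strongly ergodic, and the projections of $X$ onto the finite quotients of $G$ are equivariant. Their product is injective, so it is not carried by a countable set.

\smallskip

2)\ Nor can strong ergodicity. Let $\Gamma = \bigoplus_{\Ndb} \Zdb/2\Zdb$ act on $X = \{0,1\}^{\Ndb}$, with the uniform product measure, by changing coordinates. Let $G = \bigoplus_{\Ndb} \Zdb$ and $c(\gamma,x) = \gamma x - x$. The coordinate maps $X \to \Zdb$ are equivariant, where $G$ acts on the $i$th copy of $\Zdb$ through its $i$th summand. Again their product is injective.
\end{example}

\section{The convex hull of a cocycle} \label{hull}

Zimmer showed that a cocycle with values in an algebraic group has a smallest reduction to an algebraic subgroup \cite[Section 9.2]{Zim}. His argument rests on the descending chain condition for such subgroups. Relatively convex subgroups satisfy no chain condition, but Theorem \ref{prod} takes its place.

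\begin{theorem} \label{ch}
Suppose that the action of $\Gamma$ is strongly ergodic, and let $c : \Gamma \times X \to G$ be a cocycle. There is a relatively convex subgroup $H$ of $G$, and an equivariant map $F_0 : X \to G/H$, such that every equivariant map $F$ from $X$ to an ordered $G$-set satisfies
\begin{equation} \label{min}
\Stab_G(F_0(x)) \subset \Stab_G(F(x)) \qquad \text{for almost every } x .
\end{equation}
The subgroup $H$ is unique up to conjugacy.
\end{theorem}

\begin{proof}
For an equivariant map $F$ into an ordered $G$-set put
$$s(F) = \sum_{g \in G} p_g \, \mu(\{ x : g F(x) = F(x) \}) .$$
Such maps exist, since a single point is an ordered $G$-set. Let $s_0$ be the infimum of the numbers $s(F)$, and choose $F_i : X \to \Omega_i$ with $s(F_i) \to s_0$. By Theorem \ref{prod}, after a change on a null set the map $F_0 = (F_i)_{i \geq 1}$ takes its values in one orbit in $\prod_i \Omega_i$. With the lexicographic order this orbit is an ordered $G$-set, which we identify with $G/H$. An element fixing $F_0(x)$ fixes every $F_i(x)$. Hence $s(F_0) \leq s(F_i)$ for all $i$, and so $s(F_0) = s_0$.

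Now let $F : X \to \Omega'$ be equivariant, with $\Omega'$ an ordered $G$-set. The pair $(F_0,F)$ is an equivariant map into the lexicographic product $G/H \times \Omega'$, so that $s((F_0,F)) \geq s(F_0)$. On the other hand, for each $g$ the set where $g$ fixes $(F_0(x),F(x))$ is contained in the set where $g$ fixes $F_0(x)$. Since $p_g > 0$, these two sets agree up to a null set. As $G$ is countable this proves (\ref{min}).

Two maps with the property of $F_0$ have the same stabilizers almost everywhere, which gives the uniqueness.
\end{proof}

We call $H$ the {\em convex hull} of $c$. Example \ref{exs} 2) shows that it need not exist without strong ergodicity.

\begin{corollary} \label{nofix}
In the situation of Theorem {\rm \ref{ch}}, $c$ is cohomologous to a cocycle $c'$ with values in $H$ which admits no equivariant map to an ordered $H$-set without fixed points.
\end{corollary}

\begin{proof}
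Write $F_0(x) = f(x)H$ and let $c' = c^f$. Translating (\ref{min}) by $f(x)^{-1}$ shows that $H$ fixes $F(x)$ almost everywhere, whenever $F$ is a $c'$-equivariant map into an ordered $G$-set.

Suppose that $F$ is a $c'$-equivariant map into an ordered $H$-set. We may assume that the latter is a single orbit $H/K$. By Lemma \ref{trans}, $G/K$ is an ordered $G$-set, and it contains $H/K$. So $H$ fixes $F(x)$ for almost every $x$, and the ordered $H$-set has a fixed point.
\end{proof}

\section{Cocycles and property (T)--preliminary considerations} \label{kaz}

By the {\em Kazhdan setting} we mean either of the following two situations.
\begin{enumerate}
\item[(a)] The group $\Gamma$ has property (T) and preserves $\mu$. All cocycles are allowed.
\item[(b)] The group $\Gamma$ is countable and preserves $\mu$, and its orbit equivalence relation $\R$ has property (T). Only cocycles of $\R$ are allowed, that is, those for which $c(\gamma,x)$ depends only on the pair $(\gamma x,x)$.
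\end{enumerate}
In (b) we use the definition of Moore and Zimmer (see \cite{Moo,AD}). Namely, let $\pi$ be a cocycle of $\R$ with values in the unitary group of a separable Hilbert space. If there are fields of unit vectors $\xi_n$ on $X$ with $\| \pi(y,x)\xi_n(x) - \xi_n(y) \| \to 0$ for almost every $(y,x) \in \R$, then there is a field of unit vectors $\xi$ with $\pi(y,x) \xi(x) = \xi(y)$ almost everywhere. Every ergodic countable p.m.p.\ equivalence relation is the orbit relation of a countable group, so (b) covers all those with property (T). In both situations the allowed cocycles are closed under cohomology.

The next two lemmas are standard in substance; the first part of Lemma \ref{kz} is the argument of \cite[Theorem 9.1.1]{Zim}. We include the proofs in the form that we need.

\begin{lemma} \label{ptw}
Let $\pi$ be a continuous unitary representation of a group $\Gamma$ with property {\rm (T)}. If there are unit vectors $\xi_n$ with $\| \pi(\gamma)\xi_n - \xi_n \| \to 0$ for each $\gamma$, then $\pi$ has a nonzero invariant vector.
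\end{lemma}

\begin{proof}
The functions $\phi_n(\gamma) = \| \pi(\gamma)\xi_n - \xi_n \|$ are continuous, symmetric and subadditive. By Egorov's theorem they tend to $0$ uniformly on a set $A$ of positive Haar measure. Hence they do so on $AA^{-1}$, which is a neighbourhood of the identity, and on each of its translates. So the convergence is uniform on compact sets, and property (T) applies.
\end{proof}

\begin{lemma} \label{kz}
In the Kazhdan setting the following hold.
\begin{itemize}
\item[(1)] Every allowed cocycle $c$ with values in $G$ admits an equivariant map to every amenable ordered $G$-set.
\item[(2)] The action of $\Gamma$ is strongly ergodic.
\end{itemize}
\end{lemma}

\begin{proof}
(1)\ Let $\Omega$ be an amenable ordered $G$-set, with unit vectors $v_n$ as in the definition. In case (a) define a unitary representation on $L^2(X,\ell^2(\Omega))$ by $(\pi(\gamma)\xi)(\gamma x) = c(\gamma,x)\xi(x)$. It is measurable on a separable Hilbert space, hence continuous. Viewing $v_n$ as a constant function, dominated convergence gives
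$$\| \pi(\gamma) v_n - v_n \|^2 = \int_X \| c(\gamma,x) v_n - v_n \|^2 \, d\mu(x) \to 0 .$$
By Lemma \ref{ptw} there is a nonzero equivariant map $\xi : X \to \ell^2(\Omega)$. In case (b) we obtain such a map by applying the definition of property (T) to the constant fields $v_n$.

By ergodicity $\xi(x) \neq 0$ almost everywhere. So the function $t \mapsto |\xi(x)(t)|$ attains its maximum on a nonempty finite subset of $\Omega$. Let $F(x)$ be the least element of this subset. Then $F$ is Borel, and it is equivariant because $G$ preserves the order.

(2)\ In case (a), suppose that $(A_n)$ violates strong ergodicity. Passing to a subsequence, we may assume that $\mu(A_n)(1-\mu(A_n))$ is bounded away from $0$. Apply Lemma \ref{ptw} to the normalizations of the functions $1_{A_n} - \mu(A_n)$, in the orthogonal complement of the constants in $L^2(X)$. We obtain a nonconstant invariant function, contradicting ergodicity.

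In case (b) we use a theorem of Jones and Schmidt \cite{JS}. If an ergodic action of a countable group is not strongly ergodic, then there is a map $\theta$ from $X$ to a standard Borel space, with $\theta_*\mu$ atomless, which carries almost every orbit into an orbit of a fixed aperiodic automorphism $T$. The equation $\theta(y) = T^{n(y,x)}\theta(x)$ then defines a cocycle $n$ of $\R$ with values in $\Zdb$. By (1), applied to the action of $\Zdb$ on itself, $n(y,x) = F(y) - F(x)$ for some $F : X \to \Zdb$. The map $x \mapsto T^{-F(x)}\theta(x)$ is invariant, hence essentially constant. Thus $\theta_*\mu$ is carried by a countable set, a contradiction.
\end{proof}

We can now pass to the limit in the situation discussed in the Introduction.

\begin{proposition} \label{res}
Suppose that the action of $\Gamma$ is strongly ergodic. Let $(N_i)$ be a family of normal subgroups of $G$ with trivial intersection, such that each $G/N_i$ is left-orderable. If the image of a cocycle $c$ in each $G/N_i$ is a coboundary, then $c$ is a coboundary.
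\end{proposition}

\begin{proof}
Each $G/N_i$ is an ordered $G$-set in which every stabilizer is $N_i$, and by hypothesis it receives an equivariant map. By (\ref{min}) and normality, the convex hull of $c$ is contained in every $N_i$. So the convex hull is trivial.
\end{proof}

\begin{remark}
A torsion-free nilpotent group is left-orderable and amenable. Thus Lemma \ref{kz} and Proposition \ref{res} already answer our question for residually torsion-free nilpotent targets. In case (a) the quotients may more generally be any left-orderable groups with the Haagerup property. Indeed by \cite{Jol} a cocycle with values in such a quotient reduces to a finite subgroup, and that subgroup is trivial.
\end{remark}

\section{The rigidity theorem for general locally indicable groups} \label{gen}

A locally indicable group need not have any nontrivial abelian quotient, and its convex subgroups need not be normal or well ordered. Working with the convex hull allows us to ignore both of these issues.

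\begin{theorem} \label{main}
Let $G$ be a countable locally indicable group.
\begin{itemize}
\item[(1)] Let $\Gamma$ be a locally compact second countable group with property {\rm (T)}, with an ergodic p.m.p.\ action on $(X,\mu)$. Then every cocycle $\Gamma \times X \to G$ is a coboundary.
\item[(2)] Let $\R$ be an ergodic countable p.m.p.\ equivalence relation with property {\rm (T)}. Then every cocycle $\R \to G$ is a coboundary.
\end{itemize}
\end{theorem}

\begin{proof}
In either case we are in the Kazhdan setting, with an allowed cocycle $c$. The action is strongly ergodic by Lemma \ref{kz} (2), so $c$ has a convex hull $H$. Let $c'$ be the cohomologous $H$-valued cocycle given by Corollary \ref{nofix}.

Suppose that $H \neq \{ e \}$. As a subgroup of $G$ it is locally indicable. By Lemma \ref{li} there is an amenable ordered $H$-set $\Omega$ with no fixed point. By Lemma \ref{kz} (1), applied to $c'$ and $H$, there is a $c'$-equivariant map $X \to \Omega$. This contradicts Corollary \ref{nofix}. Hence $H = \{ e \}$, and $c$ is a coboundary.
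\end{proof}

\begin{remark}
1)\ The proof gives information for an arbitrary countable target. In the Kazhdan setting the convex hull $H$ has no amenable ordered $H$-set without fixed points. In particular $H$ has no nontrivial homomorphism to $\Rdb$, and is not the union of an increasing sequence of proper relatively convex subgroups.

\smallskip

2)\ Relative property (T) is not enough. Let $F_2$ be a free subgroup of finite index in $SL_2(\Zdb)$. The group $G = \Zdb^2 \rtimes F_2$ is locally indicable, and the pair $(G,\Zdb^2)$ has relative property (T). For any p.m.p.\ action of $G$, the restriction to $\Zdb^2$ of the cocycle $c(g,x) = g$ is not a coboundary, since $G$ carries no $\Zdb^2$-invariant probability measure. This example also shows that locally indicable groups need not have the Haagerup property, so that Theorem \ref{main} is not a case of \cite{Jol}.
\end{remark}

\section{Torelli groups and orbit equivalence relations} \label{app}

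The first result says that a locally indicable normal subgroup is invisible to cocycle rigidity. Its proof is the usual passage to a finite extension of the action (compare the stability properties in \cite{GHL}).

\begin{corollary} \label{ext}
Let $\Gamma$ and $(X,\mu)$ be as in Theorem {\rm \ref{main} (1)}, and let $N$ be a locally indicable normal subgroup of a countable group $G$. A cocycle $c : \Gamma \times X \to G$ reduces to a finite subgroup of $G$ if and only if its image in $G/N$ reduces to a finite subgroup of $G/N$.
\end{corollary}

\begin{proof}
Only the `if' part needs proof. Replacing $c$ by a cohomologous cocycle, and $G$ by the preimage of the finite subgroup, we may assume that $G/N$ is finite. Let $\Gamma$ act on $Y = X \times G/N$ by $\gamma(x,t) = (\gamma x, c(\gamma,x)t)$. This action preserves the product of $\mu$ with the uniform probability measure. An invariant subset of positive measure meets almost every fibre, and so has measure at least $1/|G/N|$. Hence there is an invariant set $Y_0$ of positive measure on which the action is ergodic.

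Regard $c$ as a cocycle over $Y_0$. The map $(x,t) \mapsto t$ reduces it to $N$, so by Theorem \ref{main} there is an equivariant map $F : Y_0 \to G$. Then
$$x \mapsto \{ F(x,t) : (x,t) \in Y_0 \}$$
is an equivariant map from $X$ to the set of nonempty finite subsets of $G$. That $G$-set is countable and has finite stabilizers. The map takes its values almost everywhere in one orbit, which gives the required reduction.
\end{proof}

The {\em Torelli subgroup} of $\Out(F_n)$, or of the mapping class group of a closed orientable surface of genus at least $2$, is the kernel of the action on first integral homology. These subgroups are residually torsion-free nilpotent \cite{BL,Hain}, and therefore locally indicable. So we obtain the following.

\begin{corollary} \label{tor}
Let $\Gamma$ and $(X,\mu)$ be as in Theorem {\rm \ref{main} (1)}, and let $G$ be $\Out(F_n)$ or the mapping class group of a closed orientable surface of genus $g \geq 2$. Every cocycle with values in the Torelli subgroup of $G$ is a coboundary. A cocycle with values in $G$ reduces to a finite subgroup if and only if the induced cocycle with values in $GL_n(\Zdb)$, respectively $Sp_{2g}(\Zdb)$, does.
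\end{corollary}

\begin{remark}
For the higher rank sources of \cite{GHL} no condition on homology is needed. For general Kazhdan sources some condition is unavoidable, since $\Out(F_n)$ itself has property (T) when $n \geq 5$ \cite{KNO,KKN}.
\end{remark}

We finish with the consequence for orbit equivalence. Recall that the full group of an equivalence relation consists of the automorphisms which move almost every point within its class.

\begin{corollary} \label{oe}
Let a countable locally indicable group $G$ act freely on a standard probability space $(Y,\nu)$, preserving $\nu$, and let $\mathcal{S}$ be its orbit equivalence relation.
\begin{itemize}
\item[(1)] If $A \subset Y$ has positive measure, then no ergodic subrelation of $\mathcal{S}_{|A}$ with infinite classes has property {\rm (T)}.
\item[(2)] Every countable subgroup of the full group of $\mathcal{S}$ with property {\rm (T)} has finite orbits almost everywhere.
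\end{itemize}
\end{corollary}

\begin{proof}
For $(y,x) \in \mathcal{S}$ let $c(y,x)$ be the unique $g \in G$ with $y = gx$. Consider a subrelation, with an invariant ergodic probability measure, on which $c(y,x) = f(y)f(x)^{-1}$ for some $f$. Then $x \mapsto f(x)^{-1}x$ is invariant, hence essentially constant. So the measure is carried by a countable set. Being invariant and ergodic, it is carried by a single finite class.

Assertion (1) now follows from Theorem \ref{main} (2). For (2), apply Theorem \ref{main} (1) and the last paragraph to almost every measure in the ergodic decomposition of $\nu$ under the Kazhdan subgroup.
\end{proof}

\begin{remark}
It was clear beforehand that a locally indicable group has no infinite Kazhdan subgroup. Corollary \ref{oe} is not a formal consequence of this, since rigidity can appear in the von Neumann algebra of a group without appearing in any subgroup. Chifan and Ioana \cite{CI} showed that this happens for relative property (T).
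\end{remark}

\end{document}
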